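# The Ueno–Campana varieties $E^4/\mu_6$ and $E^5/\mu_6$ are rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve with $j=0$. We prove that the diagonal quotients $E^4/\mu_6$ and $E^5/\mu_6$ are rational. These were the two remaining cases of the Ueno–Campana rationality problem. The proof fibres the fivefold birationally by product-quotient surfaces $(C\times E)/\mu_6$ that are birational to del Pezzo surfaces of degree one. We also show that $E^5/\mu_6$ is unirational over $\mathbb Q$, and we construct primitive automorphisms of positive entropy on smooth rational varieties in infinitely many odd dimensions.

## 1. Introduction

Let $E$ be a complex elliptic curve, and let $\mu_c\subset\operatorname{Aut}(E,0)$, with $c\in\{2,3,4,6\}$, act diagonally on $E^n$. For $n\ge c$ the quotient has Kodaira dimension zero [U]. The Ueno–Campana problem, which grew out of questions in [U] and [Ca], asks whether it is rational for $n<c$.

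### Previous results

For $n<c$ the quotient is rationally connected [KL, Ca], and for $n\le 2$ its rationality is classical. There are four other cases.

| $(n,c)$ | Best previous result |
|---|---|
| $(3,4)$ | Unirational (Catanese–Oguiso–Truong [COT]), then rational (Colliot-Thélène [CT]) |
| $(3,6)$ | Rational (Oguiso–Truong [OT]) |
| $(4,6)$ | Unirational (Catanese–Oguiso–Verra [COV]) |
| $(5,6)$ | Rationally connected (Kollár–Larsen [KL]) |

Rationality in the last two cases is asked in [COV, Questions 1.3, 1.4], [O1, Question 4.7] and [O2, Remark 1.3]. The first and third of these also ask whether the fivefold is unirational. Mellit [Me] proved rationality in both cases assuming three curve-counting conjectures, which he supported by computer experiments. A recent preprint [Mag] claims that rational connectedness implies unirationality in characteristic zero. We do not use that claim, and it would not give rationality.

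### New results

Let $k$ be a field of characteristic different from $2$ and $3$. Let $E$ be the curve $y^2=x^3+b$ with $b\in k^\times$, on which $\zeta\in\mu_6$ acts by $(x,y)\mapsto(\zeta^2x,\zeta^3y)$. Put $Y_n=E^n/\mu_6$.

**Theorem A.** *If $k$ contains a primitive cube root of unity $\omega$, then $Y_4$ and $Y_5$ are rational over $k$. More precisely, let $K=k(Y_3)$. There is a del Pezzo surface $S\colon y^2=x^3+f_6(t_0,t_1)$ over $K$, which is the blow-up of $\mathbb P^2_K$ at eight $K$-points, such that*
$$k(Y_4)\cong K(t),\qquad k(Y_5)\cong K(S).$$

The eight points are listed in Remark 5.2. Together with the results above, this settles the problem.

**Corollary.** *Over $\mathbb C$, the quotient $E^n/\mu_c$ is rational if and only if $n<c$.*

**Theorem B.** *The fivefold $Y_5$ is unirational over every field of characteristic different from $2$ and $3$, in particular over $\mathbb Q$.*

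We do not know whether $Y_5$ is rational over $\mathbb Q$.

An automorphism $g$ of a variety $X$ is *primitive* if there is no dominant rational map $\pi\colon X\dashrightarrow Z$ with $0<\dim Z<\dim X$ and $\pi g=g_Z\pi$ for some $g_Z\in\operatorname{Bir}(Z)$.

**Theorem C.** *In every positive dimension divisible by $2$, $3$ or $5$, there is a smooth complex projective rational variety with a primitive biregular automorphism of positive entropy.*

This was known in dimension $3$ [OT] and in even dimensions [O1]. Oguiso [O1, Question 1.9(2)] asks for rationally connected examples of odd dimension at least $7$. Theorem C gives rational examples in infinitely many such dimensions. Its proof needs Theorem A only for the multiples of $5$.

### The idea and its sources

Garbagnati and Penegini [GP] construct K3 surfaces as quotients $(C\times D)/G$, where $G$ is cyclic, $C$ is a varying cyclic cover of $\mathbb P^1$, and $D$ is a rigid curve. The eigenspaces of $G$ on $H^{1,0}(C)$ control the geometric genus, and a half twist relates the Hodge structure of the surface to that of $C$ [GP, §§4, 8].

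Take $D=E$ and $C\colon u^6=f(t)$, with $f$ squarefree of degree $6d$. The quotient is birational to $y^2=x^3+f(t)$, and the relevant eigenspace has dimension $d-1$. The case $d=2$ gives their K3 surfaces [GP, §7.1].

We take $d=1$, so that this eigenspace vanishes. The corresponding part of the Jacobian of $C$ is then isogenous to $E^4$ for every $f$, although $C$ has three moduli. This gives equivariant maps $C\to E^4$, and hence a three-dimensional family of rational surfaces
$$(C\times E)/\mu_6\longrightarrow (E^4\times E)/\mu_6=Y_5 .$$
Our proof reconstructs the surface from a general point of $Y_5$.

The tool for this is the classical Torelli theorem for a del Pezzo surface with an anticanonical curve (Looijenga, Pinkham, Mérindol; see [Mér]). Rains [R, §5] uses such pairs with extra symmetry to compute quotients by complex reflection groups, and Proposition 4.1 is in that spirit. The relevance of $E_8$, and the idea of using a divisor $Y_{n-1}\subset Y_n$ as a section of a family of rational curves, are due to Mellit [Me]. We use neither his conjectures nor any computer calculation.

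In Sections 2–5 we assume $\omega\in k$, and all fields contain $k$.

## 2. Points on curves with $j=0$

Let $R=\mathbb Z[\omega]$ be the ring of Eisenstein integers. It acts on every elliptic curve $\Gamma$ with $j=0$: the element $\omega$ acts as the unique automorphism $[\omega]$ whose differential at the origin is $\omega$. On $y^2=x^3+c$ this is $(x,y)\mapsto(\omega x,y)$.

A *configuration of rank $n$* over a field $F$ is a pair $(\Gamma,\varphi)$. Here $\Gamma/F$ is an elliptic curve with $j=0$, and $\varphi\colon M\to\Gamma(F)$ is an injective $R$-linear map from a free $R$-module of rank $n\geq1$. It is *defined over* a subfield $F_0\subset F$ if it is $F$-isomorphic to the base change of a configuration over $F_0$.

Let $V_n\subset\mathbb A^{2n}$ be given by
$$\xi_1=\eta_1,\qquad \eta_1^2-\xi_1^3=\dots=\eta_n^2-\xi_n^3\ne0 .$$
The map $\xi_1\colon V_n\to\mathbb A^1\setminus\{0,1\}$ is smooth with geometrically integral fibres. So $V_n$ is geometrically integral of dimension $n$.

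**Lemma 2.1.**

1. *A configuration has a smallest field of definition $k(\Gamma,\varphi)\subset F$. This field does not change when $F$ is enlarged.*
2. *We have $k(Y_n)\cong k(V_n)$, and there is a configuration of rank $n$ over this field that is defined over no smaller field.*
3. *If the rank is $n$ and $k(\Gamma,\varphi)$ has transcendence degree $n$ over $k$, then $k(\Gamma,\varphi)\cong k(Y_n)$.*
4. *Restricting $\varphi$ to a submodule of finite index does not change the transcendence degree of $k(\Gamma,\varphi)$.*

*Proof.* (1) Choose an equation $y^2=x^3+c$ for $\Gamma$, and let $(x_i,y_i)$ be the images of a basis of $M$. The equation is unique up to the scaling $(x,y,c)\mapsto(u^2x,u^3y,u^6c)$. The first point is not torsion, so $x_1y_1\neq0$. Put
$$u=x_1/y_1,\qquad \xi_i=u^2x_i,\qquad \eta_i=u^3y_i. \tag{2.1}$$
The $\xi_i,\eta_i$ are invariant under scaling, so they lie in every field of definition. They are also the coordinates of the given points on the model $y^2=x^3+\eta_1^2-\xi_1^3$. Hence they generate the smallest field of definition. They define a point of $V_n(F)$.

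(2) Apply (2.1) to the $n$ projections $E^n\to E$, viewed as points over $k(E^n)$. The $\xi_i,\eta_i$ are $\mu_6$-invariant, and $k(E^n)=k(\xi,\eta)(u)$ with $bu^6=\eta_1^2-\xi_1^3$. Comparing degrees gives $k(\xi,\eta)=k(Y_n)$. This field has transcendence degree $n$, so $(\xi,\eta)$ is the generic point of $V_n$.

(3) Here too $(\xi,\eta)$ is the generic point of $V_n$.

(4) The field $F_0$ of the restricted configuration lies in $k(\Gamma,\varphi)$. On its model over $F_0$, each point of $\varphi(M)$ has a positive multiple that is $F_0$-rational. So its coordinates are algebraic over $F_0$. ∎

The next lemma is due to Oguiso and Truong [OT]. The proof below does not need $\omega\in k$.

**Lemma 2.2.** *The variety $V_3$ is rational over $k$.*

*Proof.* Put $a_i=\xi_i/\xi_1$ and $b_i=\eta_i/\xi_1$ for $i=2,3$. The equations become $b_i^2-1=\xi_1(a_i^3-1)$. Eliminating $\xi_1$ leaves
$$(a_3^3-1)(b_2^2-1)=(a_2^3-1)(b_3^2-1).$$
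This is a smooth conic over $k(a_2,a_3)$ with the rational point $(1,1)$. ∎

## 3. Marked del Pezzo surfaces

Let $N$ be the lattice with orthogonal basis $h,e_1,\dots,e_8$, where $h^2=1$ and $e_i^2=-1$. Put
$$\kappa=3h-\sum e_i,\qquad \Lambda=\kappa^\perp .$$
Then $\kappa^2=1$ and $N=\mathbb Z\kappa\oplus\Lambda$, and $\Lambda$ is the negative definite $E_8$ lattice. A *root* is an element of $\Lambda$ of square $-2$.

A *marked surface* over $F$ is a del Pezzo surface $S/F$ of degree one together with an isometry $m\colon N\xrightarrow{\sim}\operatorname{Pic}S$ such that $m(\kappa)=-K_S$. We use the following standard facts [D].

**(D1)** The blow-up of $\mathbb P^2_F$ at eight distinct $F$-points is a del Pezzo surface if and only if the points are in general position. This means that no three lie on a line, no six lie on a conic, and no cubic through all eight is singular at one of them. Every marked surface arises in this way: the $m(e_i)$ are classes of disjoint $(-1)$-curves, and $|m(h)|$ contracts them.

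**(D2)** The system $|-K_S|$ is a pencil. Its members are geometrically integral of arithmetic genus one. Any two meet transversally at the unique base point $o\in S(F)$. Consequently $\Gamma\mapsto T_o\Gamma$ is an $F$-isomorphism from the pencil to the projective line of tangent directions at $o$.

An isomorphism of marked surfaces is induced by the projective transformation that matches the first four blown-up points. This gives a third fact.

**(D3)** If two marked surfaces over $F$ become isomorphic over an extension of $F$, then the isomorphism is unique and is defined over $F$.

Let $\Gamma\in|-K_S|$ be smooth, and take $o$ as its origin. The *period* of $\Gamma$ is the homomorphism
$$\varphi_\Gamma\colon\Lambda\to\operatorname{Pic}^0\Gamma=\Gamma(F),\qquad \lambda\mapsto m(\lambda)|_\Gamma .$$
We need the Torelli theorem over arbitrary fields, so we include its proof.

**Lemma 3.1.**

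1. *Let $\Gamma/F$ be an elliptic curve and let $\varphi\colon\Lambda\to\Gamma(F)$ be a homomorphism that vanishes on no root. Then $\Gamma$ is an anticanonical curve with period $\varphi$ on some marked surface over $F$.*
2. *Let $\Gamma\subset S$ and $\Gamma'\subset S'$ be smooth anticanonical curves on marked surfaces. Every isomorphism of elliptic curves $g\colon\Gamma\to\Gamma'$ with $g\circ\varphi_\Gamma=\varphi_{\Gamma'}$ extends to an isomorphism of marked surfaces.*

*Proof.* (1) Extend $\varphi$ to $\rho\colon N\to\operatorname{Pic}\Gamma$ by $\rho(\kappa)=\mathcal O(o)$, where $o$ is the origin. Then $\deg\rho(d)=d\cdot\kappa$. Embed $\Gamma$ as a plane cubic by $\rho(h)$, and define $p_i\in\Gamma(F)$ by $\mathcal O(p_i)=\rho(e_i)$.

Suppose that two of the $p_i$ coincide, or that general position fails. In the second case, intersect the offending line, conic or singular cubic with $\Gamma$. In either case $\rho$ vanishes on a class of one of the forms
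$$e_i-e_j,\qquad h-e_i-e_j-e_l,\qquad 2h-e_{i_1}-\dots-e_{i_6},\qquad \kappa-e_i .$$
These are all roots, which is a contradiction.

So the blow-up at the $p_i$ is a marked surface. The strict transform of $\Gamma$ is anticanonical, and restriction to it is $\rho$. In particular the base point is $o$ and the period is $\varphi$.

(2) Since $-K_S|_\Gamma=\mathcal O(o)$, the period determines the whole restriction map $\rho\colon N\to\operatorname{Pic}\Gamma$. The contraction in (D1) embeds $\Gamma$ by the complete system $|\rho(h)|$, and its $i$-th centre is the point of class $\rho(e_i)$. The same holds for $\Gamma'$. So $g$ is induced by a projective transformation matching the centres, and this lifts to the blow-ups. ∎

The next lemma is what yields a birational map, and not just a map of finite degree.

**Lemma 3.2.** *Let $v\in\Lambda$ satisfy $v^2=-4$. Let $S$ be a marked surface over $F_0$, and let $F\supset F_0$ be any extension. If a smooth anticanonical curve $\Gamma\subset S_F$ satisfies $\varphi_\Gamma(v)=0$, then it is the base change of an anticanonical curve on $S$.*

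*Proof.* Put $D=m(2\kappa+v)$. Then $D^2=0$ and $-K_S\cdot D=2$. Since $K_S-D$ has negative anticanonical degree, Riemann–Roch gives $h^0(D)\ge2$.

The class $D+K_S=m(\kappa+v)$ is not effective, even over $\bar F$. Indeed, it has anticanonical degree $1$ and square $-3$, so an effective representative would be an integral curve of arithmetic genus $-1$.

By hypothesis $D|_\Gamma\cong\mathcal O(2o)$. The restriction map
$$H^0(S_F,D)\to H^0(\Gamma,\mathcal O(2o))$$
is injective because $D+K_S$ is not effective. Its target has dimension $2$, so it is bijective. Hence exactly one $Q\in|D|$ passes through $o$, and $Q|_\Gamma=2o$. Vanishing at $o$ is an $F_0$-linear condition, so $Q$ is defined over $F_0$.

We claim that $Q$ is smooth at $o$. Suppose not, and take the anticanonical curve $\Gamma'$ through another geometric point of $Q$. If $\Gamma'\not\subset Q$, then $Q\cdot\Gamma'\ge3$, whereas $Q\cdot\Gamma'=2$. If $\Gamma'\subset Q$, then $D+K_S$ is effective. Both are impossible.

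Since $Q|_\Gamma=2o$, it follows that $T_o\Gamma=T_oQ$. This line is defined over $F_0$, and by (D2) so is $\Gamma$. ∎

## 4. An automorphism of order three

Consider the roots $r_i=e_{2i-1}-e_{2i}$ for $1\le i\le4$, and
$$s_1=h-e_1-e_3-e_4,\quad s_2=h-e_3-e_5-e_6,\quad s_3=h-e_5-e_1-e_2,\quad s_4=\kappa-e_7 .$$
We have $r_i\cdot s_i=1$, and the four planes $\langle r_i,s_i\rangle$ are mutually orthogonal. Write $\operatorname{ref}_r(d)=d+(d\cdot r)r$, and put
$$w=\prod_{i=1}^4\operatorname{ref}_{r_i}\operatorname{ref}_{s_i}.$$
This isometry of $N$ fixes $\kappa$ and sends $r_i\mapsto s_i\mapsto-r_i-s_i$. Hence $w^2+w+1=0$ on $\Lambda$. Letting $\omega$ act as $w$ makes $\Lambda$ a free $R$-module of rank $4$, with $(a\lambda)^2=|a|^2\lambda^2$ for $a\in R$.

From now on let
$$v=r_1+r_2,\qquad v^2=-4 .$$
The submodule $Rv$ contains no root. If $v=av'$ with $a\in R$ and $v'\in\Lambda$, then $|a|^2\le2$, so $a$ is a unit. As $R$ is a principal ideal domain, $\Lambda/Rv$ is free of rank $3$.

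**Proposition 4.1.** *Let $S$ be a marked surface over $F$. Suppose that one smooth anticanonical curve $\Gamma_0\subset S$ has $j=0$ and an $R$-linear period. Then the same holds for every smooth anticanonical curve on $S$, over every extension of $F$.*

*Proof.* With respect to the marking $m\circ w$, the period of $\Gamma_0$ is $\varphi_{\Gamma_0}\circ w=[\omega]\circ\varphi_{\Gamma_0}$. By Lemma 3.1(2), $[\omega]$ extends to an automorphism $\sigma$ of $S$ with $\sigma_*\circ m=m\circ w$. By (D3), $\sigma^3=1$.

We show that $\sigma$ acts trivially on the anticanonical pencil, working over $\bar F$. The order of $\sigma$ is invertible in $F$. So the fixed locus $S^\sigma$ is smooth, and its Euler characteristic equals the Lefschetz number of $\sigma$ (see [DL, Theorem 3.2] in positive characteristic). The trace of $w$ on $\Lambda$ is $-4$, so
$$\chi(S^\sigma)=2+\operatorname{tr}(w\mid N)=2+1-4=-1 .$$
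Therefore $S^\sigma$ contains a smooth irreducible curve of genus at least $2$. By (D2) this curve lies in no member of the pencil, so it meets infinitely many members away from $o$. Each of those members is $\sigma$-stable. Hence $\sigma$ acts trivially on the pencil.

By (D2), $d\sigma_o$ preserves every tangent direction, so it is a scalar. The scalar is $\omega$, as we see on $T_o\Gamma_0$.

Thus on any smooth member $\Gamma$, the map $\sigma$ induces an automorphism of order $3$ that fixes $o$ and has differential $\omega$. So $j(\Gamma)=0$ and $\sigma|_\Gamma=[\omega]$. Restricting $\sigma_*\circ m=m\circ w$ to $\Gamma$ gives $[\omega]\circ\varphi_\Gamma=\varphi_\Gamma\circ w$. ∎

## 5. Proof of Theorem A

Let $(\Gamma_0,\psi)$ be a configuration over a field $K$, with $\psi\colon\Lambda/Rv\to\Gamma_0(K)$. The induced map $\varphi_0\colon\Lambda\to\Gamma_0(K)$ has kernel $Rv$, so it vanishes on no root. Lemma 3.1 gives a marked surface $S/K$ on which $\Gamma_0$ has period $\varphi_0$.

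Choose a $K$-basis $t_0,t_1$ of $H^0(S,-K_S)$. Let $L=K(t)$, and let $\Gamma\subset S_L$ be the generic member $t_1=t\,t_0$. It is smooth because $\Gamma_0$ is. By Proposition 4.1, it has $j=0$ and its period $\varphi\colon\Lambda\to\Gamma(L)$ is $R$-linear.

The map $\varphi$ is injective. To see this, blow up $o$ to get an elliptic fibration with generic fibre $\Gamma$. If $\varphi(\lambda)=0$, the pullback of $m(\lambda)$ is the class of a vertical divisor. All fibres are integral, so this class is a multiple of the fibre class. Then $\lambda^2=0$, and so $\lambda=0$.

Thus $(\Gamma,\varphi)$ is a configuration of rank $4$ over $L$. Now pass to the field $L(\Gamma)=K(S)$, and let $P$ be the generic point of $\Gamma$. Define
$$\varphi^+\colon\Lambda\oplus R\to\Gamma(K(S)),\qquad(\lambda,a)\mapsto\varphi(\lambda)+aP .$$
This is injective because $P$ is not algebraic over $L$. So $(\Gamma,\varphi^+)$ is a configuration of rank $5$.

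**Proposition 5.1.** *If $k(\Gamma_0,\psi)=K$, then $k(\Gamma,\varphi)=K(t)$ and $k(\Gamma,\varphi^+)=K(S)$.*

*Proof.* Put $L_0=k(\Gamma,\varphi)\subset L$. Apply Lemma 3.1(1) to a model of $(\Gamma,\varphi)$ over $L_0$. This gives a marked surface $S'$ and an anticanonical curve $\Gamma'$, both over $L_0$. By Lemma 3.1(2) there is an isomorphism of marked surfaces
$$\iota\colon S'_L\to S_L\qquad\text{with}\qquad\iota(\Gamma'_L)=\Gamma .$$

*Step 1: $K\subset L_0$.* The curve $\iota^{-1}((\Gamma_0)_L)$ is a smooth anticanonical curve on $S'_L$ whose period vanishes on $v$. By Lemma 3.2 it is defined over $L_0$. So is its period, because the marking of $S'$ is defined over $L_0$. Hence the configuration $(\Gamma_0,\psi)_L$ is defined over $L_0$. Lemma 2.1(1) gives $K=k(\Gamma_0,\psi)\subset L_0$.

*Step 2: $t\in L_0$.* By Step 1, both $S'$ and $S\otimes_KL_0$ are marked surfaces over $L_0$. By (D3), $\iota$ is defined over $L_0$. Hence $\Gamma=\iota(\Gamma'_L)$ is an $L_0$-point of the pencil $|-K_S|$. This says that $t\in L_0$.

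Therefore $L_0=L$.

*Step 3.* The field $k(\Gamma,\varphi^+)$ contains $k(\Gamma,\varphi)=L$. Compute it by (2.1), using an equation of $\Gamma$ over $L$, a basis of $\Lambda$, and $P$ as the fifth point. Then $u\in L$, so the field contains the coordinates $\xi_5/u^2$ and $\eta_5/u^3$ of $P$. These generate $L(\Gamma)=K(S)$ over $L$. ∎

*Proof of Theorem A.* By Lemma 2.1(2), we can choose $(\Gamma_0,\psi)$ over $K=k(Y_3)$ with $k(\Gamma_0,\psi)=K$. The fields $K(t)$ and $K(S)$ have transcendence degrees $4$ and $5$ over $k$. Proposition 5.1 and Lemma 2.1(3) give
$$k(Y_4)\cong K(t),\qquad k(Y_5)\cong K(S).$$
By Lemma 2.2, $K$ is purely transcendental over $k$. Since $S$ is a blow-up of $\mathbb P^2_K$, both $Y_4$ and $Y_5$ are rational over $k$.

Finally, in characteristic different from $2$ and $3$, a del Pezzo surface of degree one has an equation $y^2=x^3+f_4(t_0,t_1)x+f_6(t_0,t_1)$ in $\mathbb P(1,1,2,3)$. Here $j(\Gamma)=0$ forces $f_4=0$. ∎

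As in [GP, §7.1], the substitution $(x,y)=(u^2X,u^3Y)$ with $(X,Y)\in E$ identifies $S$ birationally with $(C\times E)/\mu_6$, where $C$ is the curve $bu^6=f_6(1,t)$.

**Remark 5.2 (the eight points).** Put $\theta=1+2\omega\in R$. For $d\in N$ define
$$z_i(d)=d\cdot s_i-\omega\,(d\cdot r_i)\in R .$$
Evaluating on the $r_j$ and $s_j$ shows that $\theta\lambda=\sum z_i(\lambda)r_i$ for $\lambda\in\Lambda$. In particular the $z_i$ are $R$-linear on $\Lambda$. The map
$$\big((z_1-z_2+z_4)/\theta,\ z_3,\ z_4\big)$$
induces an isomorphism $\Lambda/Rv\cong R^3$, as its values on the generators $e_i-\kappa$ and $h-3\kappa$ show. These values are the coefficients in the following recipe for $S$.

Let $P_1,P_2,P_3$ be the three tautological points on $\Gamma_0/K$. Embed $\Gamma_0$ in $\mathbb P^2$ by the divisor $2(o)+(T)$, where $T=-\theta P_1+P_2+3P_3$. Then blow up
$$\begin{aligned}
p_1&=-\omega P_1+P_2+P_3, & p_2&=\omega^2P_1+P_2+P_3,\\
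p_3&=\omega^2P_1+P_3, & p_4&=-\omega P_1+P_3,\\
p_5&=-\omega^2P_2+P_3, & p_6&=-\omega P_2+P_3,\\
p_7&=-\omega P_1+(2+\omega)P_3,\quad & p_8&=\omega^2P_1+(1-\omega)P_3 .
\end{aligned}$$
The birational map $Y_3\times\mathbb P^2\dashrightarrow Y_5$ sends a point $q$ of the plane to the cubic through $p_1,\dots,p_8,q$, together with its period and the point $q$.

## 6. Proof of Theorem B

By Theorem A we may assume $\omega\notin k$. Put $k'=k(\omega)$, with Galois involution $\tau$. We apply Sections 2–5 over $k'$. The inclusion $k(V_n)\subset k(Y_n)$ given by (2.1) is an equality, because it becomes one over $k'$.

Let $\gamma$ be the isometry of $N$ that fixes $h$ and exchanges $e_{2i-1}$ with $e_{2i}$ for each $i$. Then $\gamma r_i=-r_i$ and $\gamma s_i=r_i+s_i$. Consequently
$$z_i(\gamma\lambda)=\overline{z_i(\lambda)},\qquad \gamma(\theta r_i)=\theta r_i .$$

Let $K=k(V_3)$, which is purely transcendental over $k$ by Lemma 2.2, and let $K'=K(\omega)$. Let $\Gamma_0/K$ be the tautological curve, with its points $P_1,P_2,P_3\in\Gamma_0(K)$. Define
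$$\varphi_0(\lambda)=\big(z_1(\lambda)-z_2(\lambda)\big)P_1+z_3(\lambda)P_2+z_4(\lambda)P_3\in\Gamma_0(K').$$
This map is $R$-linear with kernel $Rv$. Since $\tau(aP_i)=\bar aP_i$, it satisfies $\varphi_0\circ\gamma=\tau\circ\varphi_0$.

Form $S$, $\Gamma$, $\varphi$ and $\varphi^+$ from $\varphi_0$ as in Section 5, starting with the field $K'$. The image of $\varphi_0$ has finite index in $\bigoplus RP_i$. By Lemma 2.1(4), the configuration induced on $\Lambda/Rv$ has a smallest field of definition $K_0\subset K'$ of transcendence degree $3$. By Lemma 3.1(2), the whole construction is obtained by base change from the construction over $K_0$. So Proposition 5.1 shows that $k'(\Gamma,\varphi^+)$ has transcendence degree $5$.

We now descend to $k$. In the construction of Lemma 3.1(1), the point $\varphi_0(h-3\kappa)$ is fixed by $\tau$, so the plane embedding of $\Gamma_0$ is defined over $K$. Moreover, $\tau$ exchanges $p_{2i-1}$ and $p_{2i}$. Hence $S=S_0\otimes_KK'$, where $S_0$ is the blow-up of $\mathbb P^2_K$ at four closed points of degree two. The involution $\tau$ acts on $\operatorname{Pic}S$ as $\gamma$.

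Choose the basis $t_0,t_1$ over $K$. Then $\Gamma$ and its origin are defined over $K(t)$, and $\varphi\circ\gamma=\tau\circ\varphi$. The five points
$$\varphi(\theta r_1),\ \dots,\ \varphi(\theta r_4),\ P$$
are therefore rational over $K(S_0)$. By (2.1) they define a $K(S_0)$-point of $V_5$.

Over $R$, these five points generate a submodule of finite index in the image of $\varphi^+$. By Lemma 2.1(4), the coordinates of our point of $V_5$ generate a field of transcendence degree $5$. Thus $k(Y_5)=k(V_5)$ embeds in $K(S_0)$, which is purely transcendental over $k$. ∎

## 7. Proof of Theorem C

Take $k=\mathbb C$ and $E=\mathbb C/R$. Write the dimension as $dl$ with $d\in\{2,3,5\}$. Following Oguiso [O1], let $M\in\mathrm{GL}_d(\mathbb Z)$ be the companion matrix of the minimal polynomial of a Pisot unit $\alpha$ of degree $d$. For example, take
$$x^2-x-1,\qquad x^3-x-1,\qquad x^5-x^4-x^3+x^2-1 .$$
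Then $M$ is diagonalizable and has no eigenvalue of modulus one. Its characteristic polynomial is irreducible over $\mathbb Q(\omega)$, since $\mathbb Q(\alpha)$ is real.

On $A=(E^d)^l$, the automorphism $g=M\times\dots\times M$ commutes with $G=\mu_6^l\rtimes\mathfrak S_l$. The quotient $A/G=\operatorname{Sym}^lY_d$ is rational, because $Y_d$ is rational and symmetric powers of rational varieties are rational [Mat]. Let $X$ be a functorial projective resolution of $A/G$ [K, Theorem 3.36]. Then $g$ induces an automorphism $g_X$ of $X$.

Dynamical degrees are preserved by equivariant generically finite maps [DN, Corollary 1.2]. So the first dynamical degree of $g_X$ is $\alpha^2>1$, and $g_X$ has positive entropy by the Gromov–Yomdin theorem.

Suppose that $g_X$ is not primitive, and let $\pi\colon X\dashrightarrow Z$ be as in the definition. Let $p\colon A\dashrightarrow Z$ be the composite map. Trivializing the tangent bundle of $A$, we get a rational map
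$$\nu\colon A\dashrightarrow\operatorname{Gr}(r,\mathbb C^{dl}),\qquad x\mapsto\ker dp_x,\qquad 0<r<dl .$$
It is equivariant for the linear actions of $g$ and $G$.

We claim that $\nu$ is constant. Let $D$ be a member of the linear system without fixed components that defines $\nu$ in the Plücker embedding. Equivariance gives $g^*D\sim D$. So the positive semidefinite Hermitian form $H$ representing $c_1(D)$ is $g$-invariant. No eigenvalue of $g$ has modulus one, so $H(e,e)=0$ for every eigenvector $e$. The eigenvectors span and $H$ is semidefinite, so $H=0$. Hence $D=0$, which proves the claim.

Let $W$ be the constant value of $\nu$. Near a general point $x$, the fibre of $p$ coincides with a local piece of $x+\exp W$. So the Zariski closure of the subgroup $\exp W$ has dimension $r$. It is an abelian subvariety with tangent space $W$, and therefore $W$ is defined over $\mathbb Q(\omega)$.

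Invariance under $G$ forces $W=W_0^{\oplus l}$ for a subspace $W_0\subset\mathbb C^d$. This subspace is $M$-stable and defined over $\mathbb Q(\omega)$. By irreducibility it is $0$ or $\mathbb C^d$, which contradicts $0<r<dl$. ∎
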